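# Output-Sensitive Voronoi Diagrams via Separators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P$ be a set of $n$ points in $\mathbb R^d$, for fixed $d$, whose Voronoi diagram has $f$ faces. We compute the diagram in $O(f\log^2 n)$ expected time. For $d\ge5$, earlier bounds either exceed $f$ by a polynomial factor in the worst case or depend on the spread of $P$. The algorithm splits $P$ by a random sphere, shields the two sides from each other with auxiliary points, and withdraws these points once both sides are solved.

We also show that, in every fixed dimension, the convex hull of $n$ points with integer coordinates bounded by $U$ can be computed in $(n+f)\operatorname{polylog}U$ time, where $f$ is the number of facets.

## 1. Introduction

**Paying for the output.** The Voronoi diagram of $n$ points in $\mathbb R^d$ has between $\Theta(n)$ and $\Theta(n^{\lceil d/2\rceil})$ faces. A worst-case optimal algorithm [Cha93] can therefore be far slower than the size of its output warrants. The same holds for convex hulls, and a Voronoi diagram in $\mathbb R^d$ is a convex hull in $\mathbb R^{d+1}$. Finding the best output-sensitive bound for hulls is Problem 15 of the Open Problems Project [DMO].

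**Convex hulls.** For a hull with $f$ faces in $\mathbb R^D$, time $(n+f)\operatorname{polylog}n$ is known for (i) $D=2$ [KS86], (ii) $D=3$ [CS89], (iii) $D=4$ [CSY97], and (iv) $D=5$ [AR96]. In general dimension, Seidel [Sei86] obtained $O(n^2+f\log n)$, and Matoušek [Mat93] lowered the first term to $n^{2-2/(\lfloor D/2\rfloor+1)+\varepsilon}$. Further trade-offs appear in [Cha96, CSY97]. For $D\ge6$ and $f=\Theta(n)$, all these bounds exceed $n$ by a polynomial factor.

**Voronoi diagrams and the spread.** Miller and Sheehy [MS14] compute Voronoi diagrams in $O(f\log n\log\Phi)$ time. Here $\Phi$ is the spread, the ratio of the largest to the smallest distance in $P$. They add a well-spaced mesh to $P$ and then remove it by flips. A face is charged once for every scale that it spans, and the number of scales is not bounded by any function of $n$.

**Why is divide and conquer difficult?** Part of the input can have a much larger diagram than the whole. Bremner [Bre99] showed that this phenomenon defeats incremental hull algorithms. A subproblem must be prevented from building faces that the rest of the input will destroy.

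**Voronoi separators.** Bhattiprolu and Har-Peled [BH14] showed how to make two parts of a point set independent. They take a small ball holding a constant fraction of the points, enlarge it by a random factor, and place *guards* on its boundary. No Voronoi cell of an inner point then touches a cell of an outer point. We use this idea to compute the diagram itself.

### 1.1. Our results

**(A) Voronoi diagrams.** In every fixed dimension, we compute the Voronoi diagram in $O(f\log^2n)$ expected time, or in $O(f\log^3n)$ deterministic time. These bounds use the standard quadtree operations. Without them, the time is $f\log^{O(d)}n$. See Theorem 5.1.

*Sketch of the algorithm.* We split the points by a guarded sphere and recurse. Every face built by a subproblem then lies in a face of the final diagram. The guards are arranged in layers, so that each input point is adjacent to only $O(1)$ of them (Section 4). To merge, we remove the layers one at a time (Section 3). Because the radius is random, a point takes part in $O(1)$ removals in expectation.

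**(B) Convex hulls of integer points.** If the coordinates are integers bounded by $U$, we compute the convex hull in $(n+f)(\log U)^{O(d^2)}$ time with high probability. We also get an exact nearest-neighbor structure whose size is near-linear in that of the Voronoi diagram. See Theorem 6.5.

**Significance of the results.** Up to logarithmic factors, (A) settles the output-sensitive complexity of Voronoi diagrams. Since $\log\Phi=\Omega(\log n)$, its bound is never worse than that of [MS14]. Result (B) does the same for all convex hulls when the coordinates are polynomially bounded. To our knowledge, both are new. General hulls with arbitrary real coordinates remain open.

**How does this relate to earlier work?** The random sphere and the guards come from [BH14]. There the aim is to use few guards in total, whereas we need few guards *per point*. Removing auxiliary points by changing their weights is due to [MS14], and is related to Seidel's shelling [Sei86]. Our guards resemble the meshes of [BEG94, MPS11].

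Result (B) uses random shifts but no guards. Its tie-counting lemma is that of Miller, Peng and Xu [MPX13]. Its counting argument is in the spirit of [BB93, DGGT16], and its search hierarchy in the spirit of [DK90, AFM17].

## 2. Preliminaries

The dimension is fixed, and constant factors may depend on it. The points of $P$ are *sites*. We assume that $n>d$, that no $d+1$ sites lie on a hyperplane, and that no $d+2$ lie on a sphere.

Balls are closed. A ball *avoids* a set if its interior contains no point of the set. A nonempty subset of a point set $Y$ is a *Delaunay simplex* of $Y$ if it lies on the boundary of a ball that avoids $Y$. These simplices correspond to the faces of the Voronoi diagram.

Let $f$ be the number of Delaunay simplices of $P$, and let $\deg(p)$ be the number that contain $p$. Then $\sum_p\deg(p)\le(d+1)f$.

**Definition 2.1.** Let $Z$ be a finite set of auxiliary points, called *guards*, and let $P'\subseteq P$.

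- The set $N(p,Z)$ of *neighbors* of a site $p$ consists of the guards $z\in Z$ such that some ball avoiding $Z$ has both $p$ and $z$ on its boundary.
- The set $\mathcal D(P',Z)$ consists of the $d$-dimensional Delaunay simplices of $P\cup Z$ that have a vertex in $P'$.
- The set $Z$ *isolates* $P'$ if no ball that avoids $Z$ has a site of $P'$ on its boundary and contains a site of $P\setminus P'$.

The neighbors of $p$ determine its cell in the Voronoi diagram of $Z\cup\{p\}$. If $Z$ isolates $P'$, then so does every superset of $Z$. Our goal is to compute $\mathcal D(P,\emptyset)$.

**The model.** We use the real RAM. As is customary for quadtrees [Har11], we allow constant-time computation of $\lfloor x\rfloor$, of $\lfloor\log_2x\rfloor$, and of the smallest dyadic cube containing two given ones. Section 5 explains how to do without these operations.

Guards are displaced by a symbolic infinitesimal perturbation [EM90], so all configurations below are generic. Guard sets are never listed in full.

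## 3. Removing a batch of guards

### 3.1. Preliminaries

Suppose that $Z$ isolates $P'$, and let $W$ be a set of further guards, disjoint from $Z$, that we wish to delete. A guard $z\in W$ *threatens* a site $p$ if some ball has $p$ on its boundary, avoids $Z$, and contains $z$. We are given:

1. the set $\mathcal D(P',Z\cup W)$, with each site holding a list of its simplices;
2. a set $A\subseteq P'$ of *active* sites that includes every threatened site of $P'$;
3. for each $p\in A$, a list $\Gamma(p)$ of at most $\kappa$ guards, containing $N(p,Z)$ and all guards that threaten $p$. Here $1\le\kappa\le n^{O(1)}$.

At time $t\ge0$, the *power* of a point $q$ at a location $x$ is $\|x-q\|^2+t$ if $q\in W$, and $\|x-q\|^2$ otherwise. A set $X\subseteq P\cup Z\cup W$ is *tied* if all its points attain the minimum power at some common location. The tied sets of size $d+1$ form the weighted Delaunay triangulation $T_t$, and $T_0$ is the ordinary one.

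We use the standard description of how $T_t$ changes [ES96]. It changes only at an *event*, when a set $X$ of $d+2$ points is tied. At that moment it undergoes a *flip*. The Radon partition splits $X$ into $X^-$ and $X^+$, and the simplices $X\setminus\{q\}$ with $q\in X^-$ are replaced by those with $q\in X^+$.

Such a set $X$ must meet $W$, by general position. It causes at most one event, since the condition for a tie is linear in $t$.

### 3.2. The algorithm

**(A)** Collect the simplices that have an active vertex, and put their facets in a dictionary. We call these simplices *stored*.

**(B)** For each stored simplex $\sigma$, form the *candidates* $(\sigma,q)$ of two kinds. Either $q$ is the opposite vertex of a stored simplex sharing a facet with $\sigma$, or $q\in\Gamma(p)\setminus\sigma$ for an active $p\in\sigma$.

**(C)** Consider the location where the vertices of $\sigma$ have equal power. The power of $q$ there, minus their common power, is an affine function of $t$. If it vanishes at a future time, put the candidate in a heap with that time as its key.

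**(D)** Repeatedly extract the earliest candidate and flip $\sigma\cup\{q\}$. Store the new simplices that contain a site, and update the dictionary and the candidates.

**(E)** When the heap is empty, discard all simplices that meet $W$.

### 3.3. Correctness

**Lemma 3.1.** *Let $X$ be tied at some time, and let $p\in X\cap P'$. Then:*

*(i) $X\cap P$ is a Delaunay simplex of $P$ and is contained in $P'$;*

*(ii) if $X$ meets $W$, then all sites of $X$ are active;*

*(iii) if $p$ is active, then $X\setminus P\subseteq\Gamma(p)$.*

*Proof.* Take the ball centered at the location of the tie that has $p$ on its boundary. It avoids $P\cup Z$, has $X\setminus W$ on its boundary, and contains $X\cap W$. Thus $X\cap P$ is a Delaunay simplex of $P$, and it lies in $P'$ by isolation. Every guard of $X\cap W$ threatens every site of $X$. Every guard of $X\cap Z$ belongs to $N(p,Z)$. ∎

**Lemma 3.2.** *The algorithm performs exactly the events that involve a site of $P'$, in order of time.*

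*Proof.* Assume that the stored simplices are correct so far, and let $X$ be the next event involving a site of $P'$. By Lemma 3.1, all sites of $X$ are active.

We first show that $|X^-|\ge2$. Otherwise the flip inserts a point that was not a vertex of the triangulation. A point outside $W$ is always a vertex, because it has power zero at its own location. The cell of a point of $W$ only shrinks with time, so such a point cannot reappear.

If $X$ contains two sites, then any two simplices destroyed by the flip contain a site. Both are stored and they share a facet, so $X$ arises from a candidate of the first kind.

If $X$ contains a single site $p$, choose $q\in X^-\setminus\{p\}$. The simplex $X\setminus\{q\}$ is stored, and $q\in\Gamma(p)$ by Lemma 3.1. So $X$ arises from a candidate of the second kind.

Conversely, let $(\sigma,q)$ be the earliest candidate. We have just shown that no event destroys $\sigma$ before its key. At that time $\sigma\cup\{q\}$ is tied, so it is an event. ∎

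### 3.4. The result

**Lemma 3.3.** *The algorithm turns $\mathcal D(P',Z\cup W)$ into $\mathcal D(P',Z)$ in time $O\bigl(\kappa^{d+2}\log n\sum_{p\in A}\deg(p)\bigr)$.*

*Proof.* For all large $t$, the simplices of $T_t$ that are disjoint from $W$ are exactly the $d$-dimensional Delaunay simplices of $P\cup Z$. Simplices with a vertex in $P'$ but no active vertex take part in no event. So Lemma 3.2 gives the correct output.

Every stored simplex and every performed event is a tied set containing an active site $p$. By Lemma 3.1, it consists of a Delaunay simplex of $P$ containing $p$ and at most $d+1$ members of $\Gamma(p)$. There are $O(\kappa^{d+1}\deg(p))$ such sets. Each causes $O(\kappa)$ heap and dictionary operations, which take $O(\log n)$ time each. ∎

## 4. A separator with few guards per site

### 4.1. Preliminaries, and how to guard a cube

A *dyadic cube* is a half-open cell of a grid $2^j\mathbb Z^d$. All the cubes we use lie in one dyadic cube $C_0$. The *join* $C\vee B$ is the smallest dyadic cube containing $C$ and $B$. A family of cubes is *closed* if it contains the join of any two of its members.

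For a cube $C$ of side $s$, let $\alpha C$ be the concentric open cube of side $\alpha s$. Fix a power of two $m\ge2\sqrt d$. The guards of $C$, and of a family $\mathcal M$, are
$$G(C)=6C\cap\tfrac sm\mathbb Z^d,\qquad G(\mathcal M)=\bigcup_{C\in\mathcal M}G(C).$$
A lattice point generated by several cubes is a single guard. Note that $|G(C)|=O(1)$, and that $G(B)\subseteq3.5\,C$ for every proper dyadic subcube $B$ of $C$.

**Lemma 4.1.** *Let $C$ have side $s$. A ball that meets $4C$ and avoids $G(C)$ has diameter less than $s$.*

*Proof.* Otherwise it contains a ball of diameter $s$ that meets $4C$. This ball lies in $6C$. Its center is within $\sqrt d\,s/(2m)\le s/4$ of a lattice point, which is therefore a guard in its interior. ∎

**Lemma 4.2.** *Let $\mathcal M$ be a nonempty closed family, and let $C$ be a dyadic cube.*

*(i) If the parent of $C$ is in $\mathcal M$, then $\mathcal M\cup\{C\}$ is closed.*

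*(ii) If $C'$ is the smallest of the cubes $C\vee B$ with $B\in\mathcal M$, then $\mathcal M\cup\{C,C'\}$ is closed.*

*Proof.* Let $B\in\mathcal M$. In (i), the cube $C\vee B$ is either $C$ or the join of $B$ with the parent of $C$. In (ii), write $C'=C\vee B_0$. Then $C\vee B=C'\vee B$, and this cube is $C'$ if $B\subseteq C'$ and $B_0\vee B$ otherwise. ∎

The next lemma is the reason for working with closed families.

**Lemma 4.3.** *If $\mathcal M$ is finite and closed, then $|N(p,G(\mathcal M))|=O(1)$ for every site $p$.*

*Proof.* For each neighbor $z$, fix a cube $C_z\in\mathcal M$ with $z\in G(C_z)$. Fix also a ball $b_z$ that avoids $G(\mathcal M)$ and has $p$ and $z$ on its boundary. We may ignore a guard that coincides with $p$ before the perturbation.

*There are $O(1)$ neighbors at each scale.* Let $\tau$ be a power of two, and consider the neighbors with $\tau\le\|p-z\|<2\tau$. Those whose cube has side more than $\tau$ lie in the lattice $\frac\tau m\mathbb Z^d$, so there are $O(1)$ of them.

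For any other such $z$, the cube $C_z$ lies in one of $O(1)$ dyadic cubes of side $\tau$ near $p$. The members of $\mathcal M$ inside that cube have a join $C^*\in\mathcal M$, of side at most $\tau$. If $C_z\ne C^*$, then $b_z$ meets $4C^*$ and has diameter at least $\tau$, contradicting Lemma 4.1. Hence $z\in G(C^*)$, which leaves $O(1)$ possibilities.

*There are $O(1)$ scales with a neighbor.* Otherwise there are neighbors $z_1,\dots,z_M$ at distances $t_1,\dots,t_M$ from $p$ with $t_{i+1}\ge Kt_i$, where $K$ and $M$ are constants as large as we like. Let $\tau$ be the power of two in $(t_M/2,t_M]$.

Any two of $z_1,\dots,z_{M-1}$ are closer than $\tau/m$, so at most one of them has a cube of side more than $\tau$. The cubes of the others lie in $O(1)$ dyadic cubes of side $\tau$. Thus there are indices $i<j<l<M$ such that $C^*=C_{z_i}\vee C_{z_j}\vee C_{z_l}\in\mathcal M$ has side $s\le\tau$.

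Both $z_j$ and $z_l$ lie in $6C^*$, so $(K-1)t_j\le6\sqrt d\,s$. For large $K$, this gives $t_j<s/(4m)$. Then $\|z_i-z_j\|<s/m$, so $z_i$ and $z_j$ cannot both belong to $G(C^*)$. One of them therefore comes from a proper subcube of $C^*$ and lies in $3.5\,C^*$.

Since $p$ is within $s/4$ of that guard, we have $p\in4C^*$. But $b_{z_M}$ contains $p$ and has diameter at least $t_M\ge s$, contradicting Lemma 4.1. ∎

### 4.2. The algorithm

The input is a set $P'$ of more than $c$ sites, where $c$ is a constant fixed below. We also have a family $\mathcal M$ of cubes such that $Z_0=G(\mathcal M)$ isolates $P'$, and we know $N(p,Z_0)$ for all $p\in P'$.

The family $\mathcal M$ has an explicitly listed closed part $\mathcal E$ of $O(\log n)$ cubes, including $C_0$. Every other member has its parent in $\mathcal M$. By Lemma 4.2(i), $\mathcal M$ is closed.

**(A)** Find a ball, with center $\psi$ and radius $r$, that contains at least $|P'|/c$ sites of $P'$. Its radius should be within a constant factor of the smallest possible.

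**(B)** Choose $r'$ uniformly from $[r,2r]$. Let $S$ be the sphere of radius $r'$ about $\psi$. It splits $P'$ into $P'_{\rm in}$ and $P'_{\rm out}$.

**(C)** Let $s_0$ be the power of two in $[r,2r)$, and let $s_i=s_0/2^i$. *Layer $i$* consists of the dyadic cubes of side $s_i$ that meet $S$. Let $I\ge0$ be the first index with $s_I\le\min_{p\in P'}\operatorname{dist}(p,S)$.

**(D)** Insert the $O(1)$ cubes of layer $0$ into $\mathcal E$ one at a time, each with the extra cube of Lemma 4.2(ii). The *batch* $W_0$ consists of the new guards of these cubes.

**(E)** For $i=1,\dots,I$, add layer $i$ to $\mathcal M$ implicitly. The batch $W_i$ consists of its new guards. Write $Z_{i+1}=Z_i\cup W_i$ for $0\le i\le I$.

**(F)** All sites of $P'$ are *active* for $W_0$, with $\Gamma_0(p)=N(p,Z_0)\cup W_0$. For $i\ge1$, a site $p$ is active for $W_i$ if $\operatorname{dist}(p,S)\le6\sqrt d\,s_i$. In that case
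$$\Gamma_i(p)=N(p,Z_i)\cup\{z\in W_i:\|p-z\|\le2s_i\}.$$
For each active $p$, compute $N(p,Z_{i+1})$ from $\Gamma_i(p)$ by brute force.

**Implementation.** Step (A) takes deterministic linear time [Har11]. Along each axis, put a hyperplane through every $\lceil|P'|/c\rceil$-th site in sorted order. The optimal ball meets one of these hyperplanes in every direction, so its bounding cube contains a vertex of the resulting grid. It suffices to try these $O(1)$ vertices as centers.

A guard generated in (F) may already belong to $Z_i$. If it lies in $N(p,Z_i)$, we notice the duplicate. Otherwise it is never tied with $p$, and treating it as a member of $W_i$ in the list of $p$ has no effect.

### 4.3. Correctness

**Lemma 4.4.** *For a suitable constant $c$, each of $P'_{\rm in}$ and $P'_{\rm out}$ has at least $|P'|/c$ sites, and each is isolated by $Z_{I+1}$.*

*Proof.* The bound for $P'_{\rm in}$ holds by construction. The ball of radius $2r$ about $\psi$ is covered by a constant number $c'$ of balls of less than the optimal radius, where $c'$ does not depend on $c$. Each holds fewer than $|P'|/c$ sites. With $c=2c'$, at least half of $P'$ lies outside $S$.

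A ball that contains a site of $P'$ and meets $S$ has diameter at least $s_I$, and it meets a cube of layer $I$. By Lemma 4.1 it does not avoid $Z_{I+1}$. So a ball through a site of $P'$ that avoids $Z_{I+1}$ stays on one side of $S$. It contains no site outside $P'$, because $Z_0$ isolates $P'$. ∎

**Lemma 4.5.** *With respect to $Z_i$, every site of $P'$ threatened by a guard of $W_i$ is active for $W_i$, and $\Gamma_i(p)$ contains all guards that threaten it. Moreover, $|\Gamma_i(p)|=O(1)$, and the neighbor sets are computed correctly.*

*Proof.* The first claim is immediate for $i=0$. Let $i\ge1$, and suppose that $z\in G(C)$ threatens $p$, where $C$ is in layer $i$.

The parent of $C$ is in layer $i-1$, so its guards belong to $Z_i$. The ball witnessing the threat contains $z$, so Lemma 4.1 applies to it and this parent. Its diameter is therefore less than $2s_i$. Hence $\|p-z\|<2s_i$ and
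$$\operatorname{dist}(p,S)\le2s_i+3.5\sqrt d\,s_i\le6\sqrt d\,s_i.$$

The family of cubes is closed after every batch, by Lemma 4.2. So $|N(p,Z_i)|=O(1)$ by Lemma 4.3. The rest of $\Gamma_i(p)$ is either $W_0$ or a set of $O(1)$ nearby lattice points.

A member of $N(p,Z_{i+1})$ either lies in $N(p,Z_i)$ or threatens $p$, so it is in $\Gamma_i(p)$. A site that is not threatened keeps its neighbors. ∎

**Lemma 4.6.** *Each site of $P'$ is active for $O(1)$ batches in expectation.*

*Proof.* For $i\ge1$, the site $p$ is active only if $r'$ falls within $6\sqrt d\,s_i$ of $\|p-\psi\|$. This has probability at most $12\sqrt d\,s_i/r\le24\sqrt d/2^i$. Sum over $i$. ∎

### 4.4. The result

**Theorem 4.7.** *The algorithm splits $P'$ into two parts of size at least $|P'|/c$, and adds batches $W_0,\dots,W_I$ of guards that isolate both parts. Each batch meets the conditions of Section 3.1, with $Z=Z_i$ and $\kappa=O(1)$. If $a(p)$ is the number of batches for which $p$ is active, then $\mathbf E[a(p)]=O(1)$. The running time is $O\bigl(\log n+\sum_{p\in P'}a(p)\bigr)$.*

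*Proof.* Only the running time remains. Step (D) scans $\mathcal E$ a constant number of times. The active sets are nested, so each is obtained by filtering the previous one. The site nearest to $S$ is active for every batch, so no layer is processed without an active site. Step (F) takes constant time per active site. ∎

## 5. Computing the Voronoi diagram

### 5.1. The algorithm

Translate $P$ so that a dyadic cube $C_0$ contains all points within a sufficiently large constant times $\operatorname{diam}(P)$ of $P$. Then $C_0$ contains every cube used below. Start with $\mathcal M=\mathcal E=\{C_0\}$ and $P'=P$.

The following procedure computes $\mathcal D(P',Z_0)$, where $Z_0=G(\mathcal M)$ isolates $P'$.

**(A)** If $|P'|\le c$, use brute force on the sites of $P'$ and their $O(1)$ neighbors.

**(B)** Otherwise apply Theorem 4.7. Recurse on both parts, each with its own copy of the enlarged family $\mathcal M$. Only $\mathcal E$ is actually copied.

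**(C)** The union of the two answers is $\mathcal D(P',Z_{I+1})$. Remove the batches $W_I,W_{I-1},\dots,W_0$ in this order, using Lemma 3.3.

When the top call returns, remove $W=G(C_0)$ by Lemma 3.3. For this last removal, $Z=\emptyset$, all sites are active, and $\Gamma(p)=W$.

### 5.2. The result

**Theorem 5.1.** *Let $P$ be a set of $n$ points in general position in $\mathbb R^d$, for fixed $d$, whose Voronoi diagram has $f$ faces. The diagram, and the Delaunay triangulation, can be computed:*

*(i) in $O(f\log^2n)$ expected time;*

*(ii) in $O(f\log^3n)$ deterministic time;*

*(iii) in $f\log^{O(d)}n$ deterministic time on a real RAM without the quadtree operations.*

*Proof.* Theorem 4.7 and Lemma 3.3 show by induction that the output is $\mathcal D(P,\emptyset)$. The recursion has depth $O(\log n)$, so $\mathcal E$ always has $O(\log n)$ cubes.

(i) Apart from its recursive calls, a call on $P'$ takes time
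$$O\Bigl(\log n\sum_{p\in P'}a(p)\deg(p)\Bigr).$$
The degrees depend only on $P$. Conditioned on all earlier choices, $\mathbf E[a(p)]=O(1)$. The calls at one depth have disjoint sets of sites, so together they take $O(f\log n)$ expected time. Summing over the depths gives the bound.

(ii) The distances from $\psi$ to the sites cut $[r,2r]$ into at most $n+1$ intervals. Let $r'$ be the midpoint of the longest. Every site of $P'$ is then at distance at least $r/(2n+2)$ from $S$. So $I=O(\log n)$, and $a(p)=O(\log n)$.

(iii) Choose $r'$ as in (ii), and give each sphere a private grid. Its layer $0$ is a single cube of side $5r$ containing $S$. Its later layers consist of the cubes that meet $S$ and arise from this cube by repeated bisection. No joins are added. The cubes near an active site are found from those of the previous layer in constant time. The initial cube $C_0$ is any bounding cube of $P$.

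The family of each sphere is closed in its own grid, so by Lemma 4.3 it supplies $O(1)$ neighbors to a site. A neighbor with respect to a union of guard sets is a neighbor with respect to one of them. Hence $\kappa=O(\log n)$, and the rest of the analysis is unchanged. ∎

## 6. Convex hulls of integer points

Spheres offer no help with a general convex hull, and we do not know in advance which points are vertices. Instead, we shift the dual hyperplanes at random and let the shifts shrink gradually. The bound on the coordinates limits the number of steps.

### 6.1. Preliminaries

Let $\Delta=\{x\in\mathbb R^d:x\ge0,\ \sum x_i\le1\}$. An *instance with parameter $L$* consists of $n\le2^L$ affine functions $h_1,\dots,h_n$ on $\Delta$. Their coefficients are fractions with $L$-bit numerators and denominators.

Let $H=\max_ih_i$. A function *wins* at $x$ if it attains $H(x)$. We require that at most $L$ functions win at any one point.

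The *diagram* is the subdivision of $\Delta$ into the maximal regions on which $H$ is affine, together with their faces. Each $d$-dimensional cell has an *owner*, the first function that wins throughout it. In this section, $f$ is the least number of simplices that cover $\Delta$, each contained in one cell.

We prove the following by induction on $d$. The case $d=0$ asks for the maximum of $n$ numbers.

**Proposition 6.1.** *A randomized algorithm computes the diagram, together with a structure that returns a winner at any query point of $\Delta$. It is always correct. With probability at least $1-2^{-L}$, it takes $(n+f)L^{O(d^2)}$ time, and every query takes $L^{O(d)}$ arithmetic operations.*

We use one external result [GLS88, Chapter 6]. Consider a pointed polyhedron in fixed dimension whose facets have $O(L)$-bit coefficients, and a bounded linear objective with $O(L)$-bit coefficients. An optimal vertex can be found with $L^{O(1)}$ calls to a separation oracle and $L^{O(1)}$ further time.

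**The stages.** Let $\lambda=2L+2$. Draw independent integers $g_i\ge0$ with $\Pr[g_i\ge t]=2^{-t}$ for $t=0,1,2,\dots$. Redraw them all if one exceeds $\lambda$, which happens with probability less than $1/2$. Let $R=2^{O(L)}$ bound all differences $h_i-h_l$ on $\Delta$.

Let $\sigma_0>\dots>\sigma_T$ be consecutive numbers of the form $a2^e$, for integers $\lambda<a\le2\lambda$ and $e$. We start with $\sigma_0=\Theta(R)$, $\sigma_0\ge R$, and stop once $\sigma_T\le2^{-c_1L}$, for a large constant $c_1$. Then $T=O(L^2)$. Put $\sigma_{T+1}=0$.

*Stage $j$* consists of the functions $h_i^j=h_i+\sigma_jg_i$, with envelope $H^j$. Stage $T+1$ is the input.

From stage $j$ to stage $j+1$, each function drops by an amount between $0$ and $\delta_j=\lambda(\sigma_j-\sigma_{j+1})$. For $j<T$ we have $\delta_j\le\sigma_j$. A function $i$ is *near* at $x$ in stage $j$ if $h_i^j(x)\ge H^j(x)-2\delta_j$. In particular, a winner at $x$ in stage $j+1$ is near at $x$ in stage $j$.

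**Lemma 6.2.** *There is a $k=O(L)$ such that the following holds with probability at least $1-2^{-L-1}$. For all $x\in\Delta$ and $j\le T$, at most $k$ functions are within $4\sigma_j$ of $H^j(x)$, and at most $k$ are near at $x$ in stage $j$.*

*Proof.* Ignore the redrawing, which at most doubles the failure probability. Fix $x$ and $j$, and put $y_i=h_i(x)/\sigma_j+g_i$. Condition on the set of indices of the $k$ largest values, with ties broken by index, and on all the other values.

The $k$ largest values are now independent. By memorylessness, each exceeds the $(k+1)$-st value by at least a fresh geometric variable. If more than $k$ values are within $6$ of the maximum, then all these variables are at most $6$. This has probability $(1-2^{-7})^k$.

Take a net of $2^{O(L)}$ points in $\Delta$, so fine that every $h_i$ changes by at most $\sigma_T$ between a point and its nearest net point. A union bound over the net and the stages gives the first claim, and hence the second for $j<T$.

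For $j=T$, let $J$ be the set of functions near at $x$. They satisfy $h_i(x)\ge H(x)-3\lambda\sigma_T$. Consider the linear program that minimizes $t$ over $x'\in\Delta$, subject to $h_i(x')+t\ge h_l(x')$ for all $i\in J$ and all $l$. Its value is a nonnegative rational with $O(L)$ bits, and is at most $3\lambda\sigma_T$. For large $c_1$ it is therefore zero. All of $J$ then wins at a common point, so $|J|\le L\le k$. ∎

From now on, the time bounds assume the conclusion of Lemma 6.2. A *flag* of a diagram is a maximal chain of its faces.

**Lemma 6.3.** *For $j\le T$, the diagram of stage $j$ has $fL^{O(d)}$ flags.*

*Proof.* Write $\sigma=\sigma_j$, and fix one of the $f$ covering simplices. On it, each gap $\gamma_i=H-h_i$ is affine, with values in $[0,R]$.

Round each barycentric coordinate of a point down to a power of $1+1/\lambda$, or to zero if it is below $\sigma/((d+1)R)$. This divides the simplex into $L^{O(d)}$ classes. For $x,x'$ in the same class,
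$$\gamma_i(x')\le(1+1/\lambda)\gamma_i(x)+\sigma .$$
If $i$ wins at $x$ in stage $j$, then $\gamma_i(x)\le\lambda\sigma$, and so $\gamma_i(x')\le\gamma_i(x)+2\sigma$.

Suppose that $i$ wins at $x$ and $l$ wins at $x'$. Then
$$\sigma g_i-\gamma_i(x')\ \ge\ \sigma g_i-\gamma_i(x)-2\sigma\ \ge\ \sigma g_l-\gamma_l(x)-2\sigma\ \ge\ \sigma g_l-\gamma_l(x')-4\sigma .$$
Thus every function that wins somewhere in the class is within $4\sigma$ of $H^j(x')$. There are at most $k$ such functions.

A vertex is determined by $d+1$ constraints, taken from its winners and the facets of $\Delta$. So each class contains $L^{O(d)}$ vertices. Each vertex lies on at most $k+d+1$ constraints, and hence in $L^{O(d)}$ flags. ∎

### 6.2. The algorithm

In stage $0$, only functions with $g_i\ge\max_lg_l-1$ can win. All of them are within $2\sigma_0$ of $H^0$ everywhere, so there are at most $k$. We handle this stage by brute force.

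Suppose that we have the diagram of stage $j$ and can answer queries in it. We pass to stage $j+1$ as follows.

**(A) Find the near functions.** For each $i$, maximize $h_i^j(x)-y$ over the polyhedron $\{(x,y):x\in\Delta,\ y\ge H^j(x)\}$. Queries serve as the separation oracle. From the optimal vertex, search along edges to find all vertices at which $i$ is near.

**(B) Build the next diagram.** Take the bottom-vertex triangulation of the diagram of stage $j$. The *list* of a simplex consists of the functions near at one of its vertices. In each simplex, compute by brute force the vertices of stage $j+1$ and their winners, using only the list. Assemble the faces by sorting their sets of tight constraints.

**(C) Record successors.** For each owner $i$ of stage $j$, find a vertex $v_i$ of stage $j+1$ that maximizes $h_i^{j+1}-H^{j+1}$. Only the simplices whose lists contain $i$ are examined. Let $J_i$ be the set of owners of the cells of stage $j+1$ that contain $v_i$.

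**(D) Prepare membership tests.** For each cell $K$ of stage $j+1$, choose an interior point $o$ with $O(L)$ bits. Write the facet inequalities of $K$ as $\langle a_e,x-o\rangle\le1$. On each of the $2^d$ facets of the $\ell_1$ unit ball, apply Proposition 6.1 in dimension $d-1$ to the functions $u\mapsto\langle a_e,u\rangle$. A query in the direction $x-o$ then either confirms that $x\in K$ or returns a violated facet.

**Answering a query.** Given $x$ and an owner $i$ that wins at $x$ in stage $j$, move to the member of $J_i$ whose stage-$(j+1)$ value at $x$ is largest. While $x$ is outside the cell of the current function, move to the owner across the violated facet. Doing this for every stage in turn gives a winner in the last stage built.

### 6.3. Correctness

**Lemma 6.4.** *Steps (A)–(C) are correct. A query finds a winner of stage $j+1$ after at most $k$ membership tests.*

*Proof.* The vertices of a polyhedron at which a linear objective is at least a given value induce a connected subgraph. Here the objective is bounded and decreases along the only unbounded direction. So (A) finds all vertices at which $i$ is near.

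The envelope $H^j$ is affine on each simplex of the triangulation. A function that is near somewhere in the simplex is therefore near at one of its vertices. Hence the list contains every winner of stage $j+1$ in the simplex, and (B) is correct.

If $i$ wins somewhere in stage $j$, then the maximum of $h_i^{j+1}-H^{j+1}$ is at least $-\delta_j$. So $i$ is near at $v_i$ in stage $j$, and (C) finds this vertex.

Around $v_i$, the envelope $H^{j+1}$ equals $\max_{l\in J_i}h_l^{j+1}$. The concave function $h_i^{j+1}-\max_{l\in J_i}h_l^{j+1}$ thus has a nonpositive local maximum at $v_i$. It is therefore nonpositive on all of $\Delta$.

Consequently the first move of a query does not decrease the stage-$(j+1)$ value at $x$. Each later move increases it strictly. Every function $l$ visited satisfies
$$h_l^j(x)\ge h_l^{j+1}(x)\ge h_i^{j+1}(x)\ge H^j(x)-\delta_j .$$
So $l$ is near at $x$ in stage $j$, and at most $k$ functions are visited. ∎

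*Proof of Proposition 6.1.* Correctness uses only that $0\le g_i\le\lambda$, and follows from Lemma 6.4.

The triangulation in (B) has at most as many simplices as the diagram has flags, and each list has $O(k)$ members. By Lemma 6.3, steps (A)–(C) take $fL^{O(d)}$ time per stage, plus $n$ linear programs. This also bounds the size of the last diagram.

Consider a recursive instance in (D). Its coefficients have $O(L)$ bits. Its winners in a given direction correspond to facets of $K$ through one point, so there are at most $k+d+1$ of them. It is therefore an instance with some parameter $L'=O(L)$. Its number of functions and its number of covering simplices are both $O(\text{number of flags of }K)$.

Over all stages, these sizes sum to $fL^{O(d)}$. There are $2^{O(L)}$ recursive instances, so for a large enough $L'=O(L)$ they all meet their time bounds with probability at least $1-2^{-L-1}$.

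A query makes $O(Tk)=O(L^3)$ queries in dimension $d-1$, and so takes $L^{O(d)}$ operations. The linear programs then take $nL^{O(d)}$ time in total. Each dimension multiplies the construction time by $L^{O(d)}$, which gives $(n+f)L^{O(d^2)}$. ∎

### 6.4. The result

**Theorem 6.5.** *Let $P\subseteq\{-U,\dots,U\}^d$ be a set of $n$ points in general position, for fixed $d$ and $U\ge2$. The following time and size bounds hold with probability at least $1-1/n$, and the outputs are always correct.*

*(i) If the convex hull of $P$ has $f$ facets, it can be computed in $(n+f)(\log U)^{O(d^2)}$ time.*

*(ii) If the Voronoi diagram of $P$ has $f$ faces, one can build in $f(\log U)^{O(d^2)}$ time and space a structure that returns the exact nearest site to any point of $[-U,U]^d$ in $(\log U)^{O(d)}$ operations.*

*Proof.* Note that $\log n=O(\log U)$, so we can take $L=O(\log U)$ throughout.

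(i) After a shear with $O(\log U)$-bit coefficients, no facet is vertical. Associate with each point $p=(p',p_d)$ the function $x\mapsto\langle p',x\rangle+p_d$ on $\mathbb R^{d-1}$. The upper facets of the hull correspond to the vertices of the envelope of these functions. The winners at such a vertex are the vertices of the facet.

All these vertices lie in the interior of a simplex with $O(\log U)$-bit coordinates, which we rescale to $\Delta$. At most $d$ functions win at any point. The hull is simplicial, so the clipped diagram can be triangulated with $O(f)$ simplices. Apply Proposition 6.1, and treat the lower hull in the same way.

(ii) Apply Proposition 6.1 to the functions $2\langle p,x\rangle-\|p\|^2$ on a simplex containing $[-U,U]^d$. Their diagram is the Voronoi diagram clipped to that simplex. ∎

## 7. Conclusions

A Voronoi separator keeps subproblems from building faces that the final diagram lacks. When its guards are layered, withdrawing them costs a constant expected number of flips per face at each level of the recursion. This gives a near-optimal output-sensitive algorithm for Voronoi diagrams in every fixed dimension. For general hulls, shrinking random shifts give a similar result on integer inputs.

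Two questions remain. The first is whether Voronoi diagrams can be computed in $O(f\log n)$ time. The second is whether the dependence on $U$ in Theorem 6.5 can be removed. An affine-invariant counterpart of the sphere separator would be a natural tool for this.
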